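\documentclass[a4paper,abstract=true,headings=small]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{openproblem}[proposition]{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\mN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\Eext}{\mathcal E_{\mathrm{ext}}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\hur}{hur}
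\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title{The traces of Sobolev mappings beyond the range of the method of singular projection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a compact manifold \(\mN\) with finite fundamental group and \(p\ge3\), we investigate which maps in \(\dot W^{1-1/p,p}(\R^m;\mN)\) are traces of \(\mN\)-valued \(\dot W^{1,p}\) maps on the half-space, when analytical obstructions are present.

As a first result, we give an explicit answer for spheres and compact Lie groups for every \(p\), and for compact symmetric spaces when \(p\) is not an integer. Away from integer exponents, a map is a trace if and only if it has no topological singularity and the periods over cubes of its pulled back closed forms satisfy a Gagliardo-type condition. We also compute the least energy of an extension, up to multiplicative constants.

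As a second result, we show that, for an arbitrary such target and when \(p\) is not an integer, the analytical obstruction is entirely governed by real homotopy theory: a map without topological singularity is a trace if and only if the pullback of the minimal model of the target extends as a family of differential forms with the natural integrability.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the set of boundary values of Sobolev mappings into a compact connected manifold without boundary \(\mN\subset\R^\nu\). We work on the half-space \(\bH=\R^m\times(0,+\infty)\). For a measurable map \(u\colon\R^m\to\mN\), we let
\begin{gather*}
\cE(u)=\int_{\R^m}\int_{\R^m}\frac{|u(x)-u(y)|^p}{|x-y|^{m+p-1}}\,\dd x\,\dd y,\\
\Eext(u)=\inf\Big\{\int_\bH|DV|^p : V\in\dot W^{1,p}(\bH;\mN),\ \operatorname{tr}V=u\Big\},
\end{gather*}
and we say that \(u\) \emph{is a trace} when \(\Eext(u)<+\infty\). By Gagliardo's theorem~\cite{Ga}, we have \(\cE(u)\lesssim\Eext(u)\). Conversely, if \(\varphi\) is a mollifier supported in the unit ball, then \(U(x,t)=\varphi_t*u(x)\) satisfies \(\int_\bH|DU|^p\lesssim\cE(u)\), but \(U\) leaves the manifold.

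When \(\mN\) is \(\lfloor p-1\rfloor\)-connected, \(U\) can be brought back to \(\mN\) by the \emph{method of singular projection} of Hardt and Lin~\cite{HL}, whose range of validity in the scale \(W^{s,p}\) was determined by Detaille~\cite{De}. Van Schaftingen~\cite{VS} proved that, for \(p<m+1\), every map with \(\cE(u)<+\infty\) is a trace if and only if \(\pi_1(\mN),\dots,\pi_{\lfloor p-1\rfloor}(\mN)\) are finite and the last one is trivial. He also described the traces when these groups are merely finite and \(p\notin\mathbb N\). If one of them is infinite, then an \emph{analytical obstruction}, discovered by Bethuel and Demengel~\cite{BD} and Bethuel~\cite{Be}, prevents even some strong limits of smooth maps from being traces. For \(\mN=\bS^2\), this happens whenever \(3\le p<m+1\). Our purpose is to identify the traces in the presence of this obstruction.

We assume throughout that \(p\ge3\) and that \(\mN\) is \emph{simply connected}. This covers all targets with finite fundamental group. Indeed, \(u\) then lifts to the universal covering with a comparable energy~\cite{MVS1}, and lifting does not change \(\Eext\). We let
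\[
q=\min\{\lfloor p\rfloor,m+1\},
\]
and we say that \(p\) is \emph{critical} when \(p=q\). In particular, noninteger exponents are not critical.

Let us look at the obstruction in the model case where \(\mN=\bS^n\) and \(n\le q-1\). Let \(\alpha\) be the volume form, and assume that \(V\) is a smooth extension of \(u\). If \(F\subset\R^m\) is an \(n\)-dimensional cube of size \(r\), then the flux \(\int_Fu^*\alpha\) that enters \(F\times(0,r)\) from below has to leave through the other faces, since \(V^*\alpha\) is closed. By Hardy's inequality, this yields
\begin{equation}\label{eq:model}
\int_0^{+\infty}\int_{\R^m}\Big|\int_{x+r[0,1]^n}u^*\alpha\Big|^{p/n}\,\frac{\dd x\,\dd r}{r^p}\lesssim\int_\bH|DV|^p.
\end{equation}
If \(u\) wraps around the sphere with a large frequency \(L\) on the unit cube, then the left-hand side is of order \(L^p\), while \(\cE(u)\) is of order \(L^{p-1}\). This is the mechanism behind the examples in~\cite{Be}. For the circle, the left-hand side of~\eqref{eq:model} is a Gagliardo energy of the phase of \(u\), and the traces are known to be the maps having a phase with finite energy~\cite[Chapter~11]{BrM}. When \(n\ge2\), there is no phase to extend, and the higher homotopy groups come into play. We shall see that, for noncritical exponents, \eqref{eq:model} is nevertheless the \emph{only} analytical obstruction.

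\bigskip

A \emph{\(j\)-cube} is a triple \(F=(x,r,I)\), with \(x\in\R^m\), \(r=r_F>0\), and \(I\subset\{1,\dots,m\}\) of cardinality \(j\), that we identify with the oriented cube \(x+r[0,1]^I\). The set \(\cC_j\) of all \(j\)-cubes carries the measure \(\dd\mu=r^{-p}\,\dd x\,\dd r\), summed over \(I\). We denote by \(\Pi\) the nearest point projection onto \(\mN\). If \(\cE(u)<+\infty\) and \(j\le q-1\), then \(u_t=\Pi\circ U(\cdot,t)\) is defined on almost every \(j\)-cube for small \(t\), and \(u\) is continuous on almost every \(j\)-cube when \(j<p-1\). These facts, and the existence of the limit below, are explained in Section~\ref{sect:nec}. We fix \(\iota>0\) smaller than a third of the injectivity radius of \(\mN\).

\begin{definition}
Let \(\cE(u)<+\infty\).
\begin{enumerate}
\item[(i)] For \(2\le j\le q-1\), fix closed forms \(\alpha_i\) representing a basis of \(H^j(\mN;\R)\). The \emph{period} of \(u\) on \(F\in\cC_j\) is the vector \(\per F=(\lim_{t\to0}\int_Fu_t^*\alpha_i)_i\).
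\item[(ii)] The map \(u\) has \emph{no topological singularity} if, for almost every \(F\in\cC_q\), the restriction of \(u_t\) to \(\partial F\) is null-homotopic for small \(t\).
\item[(iii)] When \(p\) is critical, a cube \(F\in\cC_{p-1}\) is a \emph{bubble} if \(u(\partial F)\) lies in an open geodesic ball \(B\) of radius \(\iota\), and \(u_t|_F\) is nontrivial in \(\pi_{p-1}(\mN,B)\) for small \(t\).
\end{enumerate}
\end{definition}

Condition (ii) is void when \(p\ge m+1\), and (iii) does not depend on the choice of \(B\). We set
\[
\cP(u)=\sum_{j=2}^{q-1}\int_{\cC_j}|\per F|^{p/j}\,\dd\mu(F)
\quad\text{and}\quad
\cB(u)=\mu(\{\text{bubbles}\}),
\]
with \(\cB(u)=0\) when \(p\) is not critical.

Following Berdnikov and Manin~\cite{BM}, we call \(\mN\) \emph{scalable} if there is a homomorphism of algebras which assigns to each real cohomology class a bounded closed form representing it. Compact symmetric spaces, such as spheres, complex and quaternionic projective spaces, and Grassmannians, are scalable, because their harmonic forms are stable under products.

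\begin{theorem}\label{thm:main}
Assume that \(\mN\) is scalable, or that the Hurewicz homomorphism \(\pi_j(\mN)\to H_j(\mN)\) has a finite kernel for every \(j\le q-1\). If \(p\) is critical, assume in both cases that this kernel is finite for \(j=p-1\). A map \(u\) with \(\cE(u)<+\infty\) is a trace if and only if it has no topological singularity and \(\cP(u)+\cB(u)<+\infty\). In this case,
\[
C^{-1}\Eext(u)\le\cE(u)+\cP(u)+\cB(u)\le C\Eext(u),
\]
for some constant \(C>0\) independent of \(u\). The term \(\cB(u)\) may be omitted if \(\pi_{p-1}(\mN)\to H_{p-1}(\mN;\R)\) is injective.
\end{theorem}

Theorem~\ref{thm:main} applies to every simply connected target when \(p<4\), and to compact Lie groups for every \(p\). For instance, a map into \(\bS^2\) with finite Gagliardo energy and no topological singularity has a \(\dot W^{1,3}\) extension exactly when the algebraic area that it covers on squares belongs to \(L^{3/2}(\cC_2,\mu)\).

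By Serre's finiteness theorem, the only case left aside for spheres is that of \(\bS^n\), with \(n\) even, at the critical exponent \(p=2n\). One more condition appears there, due to the Hopf invariant. To state it, we recall the notion of trace for forms. Given a smooth \(j\)-form \(\alpha\) on \(\mN\), with \(j\le q-1\), let \(\tilde\alpha\) be a smooth compactly supported form on \(\R^\nu\) equal to \(\Pi^*\alpha\) near \(\mN\), and let \(\check U(x,t)=U(x,-t)\). A \(j\)-form \(\omega\in L^{p/j}(\bH)\) \emph{has trace \(u^\#\alpha\)} if, once it is extended by \(\check U^*\tilde\alpha\) to the lower half-space, its distributional differential belongs to \(L^{p/(j+1)}(\R^{m+1})\). For smooth objects, this amounts to \(\omega|_{\partial\bH}=u^*\alpha\).

\begin{theorem}\label{thm:hopf}
Let \(n\) be even, \(p=2n\le m+1\), and let \(\alpha\) be the normalized volume form of \(\mN=\bS^n\). A map \(u\) with \(\cE(u)<+\infty\) is a trace if and only if it has no topological singularity, \(\cB(u)<+\infty\), and there is a closed form \(\omega\in L^2(\bH)\) with trace \(u^\#\alpha\) such that
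\[
\cW(\omega)=\int_\bH|\omega|^2+\int_{\cC_{2n-1}}\Big|\int_{F\times(0,r_F)}\omega\wedge\omega\Big|\,\dd\mu(F)<+\infty.
\]
In this case, \emph{every} closed form \(\omega\in L^2(\bH)\) with trace \(u^\#\alpha\) satisfies
\[
\Eext(u)\lesssim\cE(u)+\cB(u)+\cW(\omega)\lesssim\Eext(u)+\int_\bH|\omega|^2.
\]
\end{theorem}

Our second main result concerns arbitrary targets. Let \(v_1,v_2,\dots\) be the generators of Sullivan's minimal model of \(\mN\)~\cite{Su,GM}, ordered by their degrees \(j_a\ge2\). They satisfy \(\dd v_a=P_a(v_1,\dots,v_{a-1})\) for some polynomials \(P_a\) without linear part, and they are represented by smooth forms \(\rho_a\) on \(\mN\) obeying the same equations. An \emph{algebraic extension} of \(u\) is a family of \(j_a\)-forms \(\omega_a\in L^{p/j_a}(\bH)\), indexed by the generators with \(j_a\le q-1\), such that
\begin{equation}\label{eq:MC}
\dd\omega_a=P_a(\omega_1,\dots,\omega_{a-1})
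\end{equation}
and \(\omega_a\) has trace \(u^\#\rho_a\). We let \(\cA(u)\) be the infimum of \(\sum_a\int_\bH|\omega_a|^{p/j_a}\) over all algebraic extensions.

\begin{theorem}\label{thm:general}
Let \(\mN\) be any simply connected compact manifold, and assume that \(p\) is not critical. A map \(u\) with \(\cE(u)<+\infty\) is a trace if and only if it has no topological singularity and admits an algebraic extension. In this case, \(\Eext(u)\simeq\cE(u)+\cA(u)\).
\end{theorem}

Therefore, neither the torsion in the homotopy groups nor the quantization of the fluxes carried by maps produces any analytical obstruction.

Let us briefly explain why the periods suffice in Theorem~\ref{thm:main}. The extension is built on a Whitney decomposition of \(\bH\), one dimension at a time. The homotopical errors made at all scales inside a box \(F\times(0,r)\), with \(F\in\cC_j\), add up, and they have to be compensated on the top of the box. The sum over the box of the \(j\)-th powers of the rescaled Lipschitz constants cannot be controlled. The sum of their \((j+1)\)-th powers can, precisely when \(j+1<p\). Now, an \(L\)-Lipschitz map on \(\bS^j\) can absorb \(L^{j+1}\) copies of a class which is invisible to homology, as in the case of the Hopf invariant. Only the homological part of the error remains, and it is measured by \(\per F\).

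We conclude this introduction with some comments on earlier work and on what is left open.

\paragraph{Other descriptions of the traces.}
Characterizations valid for every target were obtained by Isobe~\cite{Is}, through a Ginzburg--Landau penalization of the extension, and by Mazowiecka and Van Schaftingen~\cite{MaVS}, through the existence of controlled homotopies on generic skeleta. Both involve the energy of an auxiliary nonlinear extension problem for maps. Theorem~\ref{thm:main} evaluates \(\Eext(u)\) directly from \(u\). When \(p\notin\mathbb N\) and the homotopy groups are finite, we have \(\cP=0\), which is the situation of~\cite{VS}. The term \(\cB\) quantifies the obstruction at integer exponents found by Mironescu and Van Schaftingen~\cite{MVS2}.

\paragraph{Origin of the tools.}
The idea of working on a generically translated Whitney decomposition, and of keeping \(\Pi\circ U\) on the cells below which \(U\) stays close to \(\mN\), comes from~\cite{VS}. The topological input is the quantitative homotopy theory initiated by Gromov~\cite{Gr} and developed in~\cite{CDMW,Ma,BM}. In particular, Theorem~\ref{thm:general} is a Sobolev counterpart of Manin's shadowing principle~\cite{Ma}, on which it relies.

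\paragraph{The remaining cases.}
We do not treat infinite fundamental groups, nor critical exponents beyond Theorems~\ref{thm:main} and~\ref{thm:hopf}. We also do not know whether the nonlinear system~\eqref{eq:MC} can always be dispensed with.

\begin{openproblem}
For noncritical \(p\), does the conclusion of Theorem~\ref{thm:main} hold for every simply connected target?
\end{openproblem}

\section{Quantitative homotopy theory}

In this section, we gather the facts about Lipschitz maps that we shall use. We work with \emph{flat} forms, that is, bounded forms with bounded differential. They can be multiplied, pulled back by Lipschitz maps, and restricted to cells; they satisfy Stokes' formula and compute the real cohomology~\cite{Wh,BM}. The next lemma follows from the last property and the open mapping theorem.

\begin{lemma}\label{lem:cell}
Let \(D\) be a convex polyhedron, \(\eta\) a closed flat \(i\)-form on \(D\), and \(\beta\) a flat form on \(\partial D\) with \(\dd\beta=\eta\). If \(i=\dim D\), assume that \(\int_{\partial D}\beta=\int_D\eta\). Then \(\beta\) extends to a flat primitive of \(\eta\) on \(D\), bounded by \(C_D(\|\beta\|_{L^\infty}+\|\eta\|_{L^\infty})\).
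\end{lemma}

A family \((\omega_a)_a\) solving~\eqref{eq:MC} is the same as a morphism of differential algebras defined on the minimal model, and we refer to~\cite{GM,Ma} for the homotopies and the obstruction theory of such morphisms. The generators of degree \(j\) form a basis of \(\operatorname{Hom}(\pi_j(\mN),\R)\). The following statement is the shadowing principle~\cite[Theorem~4-1]{Ma}; see~\cite{BM} for flat forms. Simplices carry their standard metric.

\begin{proposition}\label{prop:manin}
Let \((K,K_0)\) be a finite simplicial pair, \(L\ge1\), and let \(f\colon K\to\mN\) be a Lipschitz map which is \(L\)-Lipschitz on \(K_0\). Let \((\omega_a)_a\) be flat forms on \(K\) solving~\eqref{eq:MC}, with \(|\omega_a|\le L^{j_a}\), which agree with \((f^*\rho_a)_a\) on \(K_0\) and are homotopic to them relative to \(K_0\). Then \(f\) is homotopic relative to \(K_0\) to a \(CL\)-Lipschitz map, where \(C\) depends only on \(\mN\), the \(\rho_a\), and \(\dim K\).
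\end{proposition}

\begin{corollary}\label{cor:shadow}
Assume that \(\dim K\le d\) and \(H^i(K,K_0;\R)=0\) for \(i<d\). Let \(f\colon K_0\to\mN\) be \(L\)-Lipschitz, with \(L\geq 1\), and have a continuous extension to \(K\). If the \(f^*\rho_a\) with \(j_a<d\) extend to flat solutions \(\omega_a\) of~\eqref{eq:MC} on \(K\) with \(|\omega_a|\le L^{j_a}\), then \(f\) has a \(CL\)-Lipschitz extension to \(K\).
\end{corollary}

\begin{proof}
Extend \(f\) to some Lipschitz map on \(K\). When \(j_a\ge d\), let \(\omega_a=f^*\rho_a\) on \(K_0\) and \(\omega_a=0\) on the other simplices. The obstruction to extending a relative homotopy between \((\omega_a)_a\) and \((f^*\rho_a)_a\) over the generators of degree \(i\) lies in \(H^i(K,K_0;\pi_i(\mN)\otimes\R)\), so that only \(i=d\) matters. Modifying \(f\) inside the \(d\)-simplices changes this obstruction by an arbitrary relative cochain with values in \(\pi_d(\mN)\). We may thus assume that it is represented by a cochain bounded independently of \(K\). We cancel it by adding bounded top-degree forms to the \(\omega_a\) with \(j_a=d\), and we apply Proposition~\ref{prop:manin}.
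\end{proof}

For \(\theta\in\pi_j(\mN)\), let \(\|\theta\|\) be the infimum of the Lipschitz constants of its representatives, and let \(\hur\theta\) be its image in \(H_j(\mN;\R)\). We have \(\|\theta\|\gtrsim1\) when \(\theta\ne0\). Placing representatives on disjoint cubes with sizes proportional to their Lipschitz constants, we find
\begin{equation}\label{eq:pack}
\Big\|\sum_i\theta_i\Big\|^j\lesssim\sum_i\|\theta_i\|^j.
\end{equation}
Since \(\pi_j(\mN)\) is finitely generated, it follows that
\begin{equation}\label{eq:finker}
\|\theta\|\lesssim1+|\hur\theta|^{1/j}\quad\text{if the Hurewicz kernel in degree \(j\) is finite.}
\end{equation}

\begin{proposition}\label{prop:top}
Let \(j\ge1\). Assume that \(\mN\) is scalable, or that its Hurewicz kernels are finite in all degrees up to \(j\).
\begin{enumerate}
\item[(i)] Every null-homotopic \(L\)-Lipschitz map \(\bS^j\to\mN\) has a \(CL\)-Lipschitz extension to the ball.
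\item[(ii)] Every finite sum \(\theta=\sum_i\theta_i\) in \(\pi_j(\mN)\) satisfies
\[
\|\theta\|\lesssim\Big(\sum_i\|\theta_i\|^{j+1}\Big)^{1/(j+1)}+|\hur\theta|^{1/j}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For small \(L\), assertion (i) is obtained in a chart, so that we may assume \(L\gtrsim1\). In (ii), we may assume \(\theta\ne0\), and the right-hand side is then bounded from below.

Assume first that the kernels are finite. Then (ii) follows from~\eqref{eq:finker}. Moreover, the generators of degree at most \(j\) are closed. By Lemma~\ref{lem:cell}, their pullbacks by a null-homotopic map extend to closed forms on the ball bounded by \(CL^{j_a}\). Corollary~\ref{cor:shadow} gives (i), which goes back to~\cite{CDMW}.

Assume now that \(\mN\) is scalable. Then (i) is part of~\cite[Theorem~A]{BM}. As \(\mN\) is formal, we may use the bigraded model~\cite{HS}. Its generators are rational and have integer weights \(w_a\ge j_a\), such that \(P_a\) is homogeneous of weight \(w_a\) and \(v_a\) is closed when \(w_a=j_a\). If \(f\colon\bS^j\to\mN\) is \(L\)-Lipschitz, Lemma~\ref{lem:cell} extends successively the \(f^*\rho_a\) with \(j_a<j\) to solutions of~\eqref{eq:MC} on the ball, with \(|\omega_a|\lesssim L^{w_a}\). For \(j_a=j\), Sullivan's formula reads \(\langle v_a,[f]\rangle=\int_{\bS^j}f^*\rho_a-\int_{\mathbb B^{j+1}}P_a(\omega)\). Hence, as in~\cite{Gr},
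\begin{equation}\label{eq:upper}
|\langle v_a,\theta\rangle|\lesssim\|\theta\|^{w_a}\quad\text{for every \(\theta\in\pi_j(\mN)\).}
\end{equation}
Let \(e_a\in\pi_j(\mN)\) be nonzero multiples of the elements of the dual basis. The distortion theorem for scalable spaces~\cite{BM} asserts that, for large \(L\), the largest integer \(d\) with \(\|de_a\|\le L\) is of order \(L^{w_a}\). Subtracting such integers greedily and using~\eqref{eq:pack}, we get \(\|de_a\|\lesssim|d|^{1/w_a}\) for every \(d\). As the \(e_a\) generate a subgroup of finite index,
\begin{equation}\label{eq:lower}
\|\theta\|\lesssim1+\max_{j_a=j}|\langle v_a,\theta\rangle|^{1/w_a}.
\end{equation}
If \(w_a=j\), then \(|\langle v_a,\theta\rangle|\lesssim|\hur\theta|\). If \(w_a\ge j+1\), then~\eqref{eq:upper} yields
\[
|\langle v_a,\theta\rangle|\lesssim\sum_i\|\theta_i\|^{w_a}\le\Big(\sum_i\|\theta_i\|^{j+1}\Big)^{w_a/(j+1)},
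\]
which proves (ii).
\end{proof}

\section{The necessary conditions}\label{sect:nec}

From now on, \(\cE(u)<+\infty\), and the hidden constants are independent of \(u\). Given a \(j\)-cube \(F=(x,r,I)\), we denote by \(\ch_\ell F\) its \(2^{\ell j}\) dyadic subcubes of size \(2^{-\ell}r\). The elements of \(\ch_1F\) are its \emph{children}, and we write \(G\preceq F\) when \(G\in\ch_\ell F\) for some \(\ell\ge0\). The \emph{top}, the \emph{prism}, and the \emph{cap} of \(F\) are
\[
T_F=F\times\{r\},\qquad\hat F=F\times[r/2,r],\qquad\cp F=T_F\cup(\partial F\times(0,r]).
\]
Let \(\lambda(F)^p\) be the mean of \(|u(y)-u(z)|^p\) over \(y,z\in B_{(\sqrt m+1)r}(x)\). By Tonelli's theorem and the usual estimates for convolutions,
\begin{equation}\label{eq:lambda}
\int_{\cC_j}\lambda^p\,\dd\mu\lesssim\cE(u)
\qquad\text{and}\qquad
r|DU|+\dist(U,\mN)\lesssim\lambda(F)\quad\text{on \(\hat F\).}
\end{equation}

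\begin{lemma}\label{lem:generic}
If \(b\in L^p(\cC_j,\mu)\), then \(\sum_{G\preceq F}r_G^{j+1-p}|b(G)|^p<+\infty\) for almost every \(F\in\cC_j\).
\end{lemma}

\begin{proof}
The integral of this sum with respect to \(x\) is \(r^j\sum_\ell(2^{-\ell}r)^{1-p}\int|b(x,2^{-\ell}r,I)|^p\,\dd x\). Integrating against \(r^{-j-1}\dd r\) over any interval \((r_0,2r_0)\) gives at most \(\int|b|^p\,\dd\mu\).
\end{proof}

Let \(j\le q-1\), and apply this to \(b=\lambda\). For almost every \(F\in\cC_j\), we find that \(DU\in L^p(F\times(0,r))\) and that \(\dist(U(\cdot,t),\mN)\to0\) uniformly on \(F\), and the same holds for the faces of \(F\). The limit defining \(\per F\) thus exists by Stokes' formula. If \(j<p-1\), Morrey's embedding shows that \(U\) extends continuously to \(F\times[0,r]\), which provides the continuous representative of \(u\) on \(F\).

We record two more facts. First, by the inequalities of Minkowski and Hardy,
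\begin{equation}\label{eq:hardy}
\int_{\cC_j}r_F^p\Big(\fint_{\cp F}|\psi|\Big)^e\,\dd\mu(F)\lesssim\int_\bH|\psi|^e\quad\text{for every \(e>1\).}
\end{equation}
Second, if a \(j\)-form \(\eta\) on \(\R^{m+1}\) vanishes outside \(\bH\), and if \(\eta\) and \(\dd\eta\) are locally integrable, then by mollification and Fubini's theorem,
\begin{equation}\label{eq:stokes}
\int_{\cp F}\eta=\int_{F\times(0,r_F)}\dd\eta\quad\text{for almost every \(F\in\cC_j\).}
\end{equation}
Boxes are always oriented so that their top inherits the orientation of \(F\).

\begin{lemma}\label{lem:period}
Let \(\alpha\) be a closed \(j\)-form on \(\mN\), with \(j\le q-1\), and let \(\omega\in L^{p/j}(\bH)\) be closed with trace \(u^\#\alpha\). Then \(\lim_{t\to0}\int_Fu_t^*\alpha=\int_{\cp F}\omega\) for almost every \(F\in\cC_j\), and the norm of this function of \(F\) in \(L^{p/j}(\mu)\) is at most \(C\|\omega\|_{L^{p/j}}\).
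\end{lemma}

\begin{proof}
The identity follows from~\eqref{eq:stokes}, applied to \(\omega-U^*\tilde\alpha\) extended by zero, and from the classical Stokes formula for \(U^*\tilde\alpha\) on \(F\times[t,r]\). The estimate follows from~\eqref{eq:hardy}.
\end{proof}

\begin{proposition}\label{prop:nec}
If \(u\) is a trace, then it has no topological singularity, and
\[
\cE(u)+\cP(u)+\cB(u)+\cA(u)\lesssim\Eext(u).
\]
\end{proposition}

\begin{proof}
Let \(V\) be an extension. Gluing \(V\) and \(\check U\) gives a \(\dot W^{1,p}\) map on \(\R^{m+1}\), and the pullback by such a map commutes with \(\dd\) on forms of degree at most \(p-1\). Hence \((V^*\rho_a)_a\) is an algebraic extension, and Lemma~\ref{lem:period} applies to \(V^*\alpha_i\). This bounds \(\cA(u)\) and \(\cP(u)\).

We recall that, if a \(W^{1,p}\) map from a disk of dimension at most \(p\) into \(\mN\) has a continuous trace, then this trace is null-homotopic~\cite[Theorems~1 and~2]{BD}. For almost every \(q\)-cube \(F\) and small \(t\), we apply this to the map equal to \(V\) on \(\cp F\) and to \(\Pi\circ\check U\) on \(\partial F\times[-t,0)\). It follows that \(u\) has no topological singularity.

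If \(p\) is critical, we apply the same fact on \(F\times[-t,r]\), for almost every \(F\in\cC_{p-1}\). We deduce that, when \(F\) is a bubble, \(V(\cp F)\) is contained in no ball of radius \(\iota\). With \(p_0=p-\frac12\), Morrey's embedding on the cap then gives \(1\lesssim r^{p_0}\fint_{\cp F}|DV|^{p_0}\). We bound \(\cB(u)\) by~\eqref{eq:hardy} with \(e=p/p_0\).
\end{proof}

\section{The characterization by periods}\label{sect:main}

This section is devoted to the proof of Theorem~\ref{thm:main}. The key tool is the following majorant, which absorbs the errors accumulated over all smaller scales. We write \(\cC=\bigcup_{j=0}^m\cC_j\).

\begin{lemma}\label{lem:majorant}
There is \(\kappa>0\) such that every nonnegative \(b\in L^p(\cC,\mu)\) has a majorant \(\Lambda\ge b\) with \(\int\Lambda^p\,\dd\mu\lesssim\int b^p\,\dd\mu\), which satisfies the following for every \(F\in\cC_j\).
\begin{enumerate}
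\item[(i)] We have \(\Lambda(F')\le\Lambda(F)\) if \(F'\) is a face of \(F\), and \(\Lambda(G)\lesssim\Lambda(F)\) if \(G\in\ch_1F\).
\item[(ii)] If \(j<p-1\), then \(\Lambda(G)\le2^{-\kappa\ell}\Lambda(F)\) for \(G\in\ch_\ell F\), and
\[
\sum_{G\preceq F}\Lambda(G)^e\lesssim\Lambda(F)^e\quad\text{for \(j+1\le e\le p\).}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(k\) be the largest integer smaller than \(p-1\). Since \(k+1<p\), we may choose \(\gamma\) with \(\frac k{k+1}<\gamma<1-\frac1p\). By induction on \(j\), we define
\[
\Lambda(F)^p=\sum_{\ell\ge0}2^{\ell(\gamma p-j)}\sum_{G\in\ch_\ell F}\Big(b(G)^p+\sum_{G'}\Lambda(G')^p\Big),
\]
where \(G'\) runs over the \((j-1)\)-dimensional faces of \(G\). By translation and scaling,
\[
\int_{\cC_j}\Lambda^p\,\dd\mu\lesssim\sum_{\ell\ge0}2^{\ell(\gamma p-p+1)}\Big(\int_{\cC_j}b^p\,\dd\mu+\int_{\cC_{j-1}}\Lambda^p\,\dd\mu\Big),
\]
and the series converges. The definition gives the inequality for faces, and also
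\[
\sum_{G\in\ch_\ell F}\Lambda(G)^p\le2^{\ell(j-\gamma p)}\Lambda(F)^p.
\]
This implies (i), as well as the first part of (ii) with \(\kappa=\gamma-k/p\). By H\"older's inequality, we get \(\sum_{G\in\ch_\ell F}\Lambda(G)^e\le2^{\ell(j-\gamma e)}\Lambda(F)^e\). This is summable, as \(\gamma(j+1)>j\) for \(j\le k\).
\end{proof}

We use random dyadic grids, as in~\cite{NTV}. Choose \(\log_2r_0\) uniformly in \([0,1)\) and independent uniform \(\epsilon_i\in\{0,1\}^m\). For \(n\in\mathbb Z\), let \(r_n=2^nr_0\), and consider the cubical lattice with vertices \(\sum_{i<n}r_i\epsilon_i+r_n\mathbb Z^m\). Let \(\cD\) be the family of the cubes of all dimensions in these lattices. They are nested, and each of them is uniformly translated. Hence the expectation of \(\sum_{F\in\cD}r_F^{m+1-p}\Lambda(F)^p\) is \((\ln2)^{-1}\int\Lambda^p\,\dd\mu\). Given \(b\ge\lambda\), we may therefore fix \(\cD\) so that
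\begin{equation}\label{eq:grid}
\sum_{F\in\cD}r_F^{m+1-p}\Lambda(F)^p\lesssim\int_\cC b^p\,\dd\mu,
\end{equation}
and so that all its cubes enjoy the properties that we know to hold almost everywhere, including Lemma~\ref{lem:generic} for \(\Lambda\).

The tops and the prisms of the cubes of \(\cD\) are the cells of a decomposition of \(\bH\). The boundary of \(\hat F\) consists of \(T_F\), the tops of the children of \(F\), and the prisms of the faces of \(F\). We let \(Y\) be the \(q\)-dimensional skeleton. In the barycentric subdivision, every \((m+1)\)-simplex meets \(Y\) along a \(q\)-simplex. Discarding the other barycentric coordinates and normalizing defines a retraction \(\Phi\) onto \(Y\). It is the identity if \(q=m+1\), and otherwise it is a singular projection \emph{in the domain}, whose singular set \(\Sigma\) has codimension \(q+1>p\).

We fix a small \(\delta>0\), independent of \(u\). A cube \(F\) is \emph{good} if \(\Lambda(F)\le\delta\), and \emph{bad} otherwise. By~\eqref{eq:lambda}, the map \(\Pi\circ U\) is defined on the prism of a good cube, and satisfies \(r_F|D(\Pi\circ U)|\lesssim\Lambda(F)\) there.

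\begin{lemma}\label{lem:skeleton}
Let \(f\colon Y\to\mN\) be locally Lipschitz. Assume that the \(q\)-cells outside a family \(\mathcal S\) come from good cubes, and that \(f=\Pi\circ U\) on them. If \(r_\sigma\) denotes the size of the cell \(\sigma\), then
\[
\Eext(u)\lesssim\int_\cC b^p\,\dd\mu+\sum_{\sigma\in\mathcal S}r_\sigma^{m+1-p}\Big(1+r_\sigma^p\fint_\sigma|Df|^p\Big).
\]
\end{lemma}

\begin{proof}
Let \(V=f\circ\Phi\). On the prism of an \(m\)-cube \(Q\) of size \(r\), we have \(|D\Phi|\lesssim r/\dist(\cdot,\Sigma)\). Integrating along the fibers of \(\Phi\), as usual for homogeneous extensions, we get
\[
\int_{\hat Q}|DV|^p\lesssim r^{m+1-q}\int_{\hat Q\cap Y}|Df|^p.
\]
Since \(\Sigma\) has codimension at least \(2\), the map \(V\) is weakly differentiable. Moreover, \(|V-U|\lesssim\lambda(Q)\) on \(\hat Q\) if \(\hat Q\) contains no cell of \(\mathcal S\), and \(|V-U|\lesssim1\) in any case. By~\eqref{eq:grid}, the right-hand side in the statement controls \(\int_\bH(|DV|^p+t^{-p}|V-U|^p)\). When it is finite, \(V\) and \(U\) have the same trace.
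\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Proposition~\ref{prop:nec}, we assume that \(u\) has no topological singularity and that \(\cP(u)+\cB(u)<+\infty\), and we construct an extension. For \(F\in\cC_j\), we let
\begin{equation}\label{eq:b}
b(F)=\lambda(F)+|\per F|^{1/j}+\mathbf 1_{\{\text{bubbles}\}}(F),
\end{equation}
where the second term is present only for \(2\le j\le q-1\). Then \(\int b^p\,\dd\mu\lesssim\cE(u)+\cP(u)+\cB(u)\). We choose \(\Lambda\) and \(\cD\) accordingly, and we only consider cubes of \(\cD\). By Lemma~\ref{lem:generic}, if \(\dim F\le q-1\), then only finitely many \(G\preceq F\) are bad. By Lemma~\ref{lem:majorant}, the faces of a good cube are good, and so are its children if its dimension is smaller than \(p-1\).

Let \(X_j\) be the union of the prisms of the cubes of dimension at most \(j\). By induction on \(j=0,\dots,q-1\), we construct a continuous map \(f\colon X_j\to\mN\) such that, for each such cube \(F\),
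\begin{enumerate}
\item[(a)] \(f\) is \(C\Lambda(F)/r_F\)-Lipschitz on \(\hat F\);
\item[(b)] \(f=\Pi\circ U\) on \(T_F\) if \(F\) is good, and on \(\hat F\) if \(F\) and its children are good.
\end{enumerate}
Assume that this has been done on \(X_{j-1}\), with \(X_{-1}=\emptyset\), and let \(F\) be a \(j\)-cube of size \(r\).

We first choose a provisional extension \(f_F\) of \(f|_{\partial T_F}\) to \(T_F\). If \(F\) is good, we take \(f_F=\Pi\circ U\). Assume that \(F\) is bad. For small \(t\), the map \(\Pi\circ U\) is defined on \(F\times(0,t]\) and agrees with \(f\) on \(\partial F\times(0,t]\). Hence \(f|_{\partial T_F}\) is null-homotopic, and Proposition~\ref{prop:top}(i) provides a \(C\Lambda(F)/r\)-Lipschitz extension \(f_F\). Here and below, one uses an arbitrary point for a cell of dimension \(0\), and a minimizing geodesic for a cell of dimension \(1\).

The maps \(f\), \(f_F\), and \(f_G\) for \(G\in\ch_1F\) define on \(\partial\hat F\) a class \(\theta_F\in\pi_j(\mN)\), with \(\|\theta_F\|\lesssim\Lambda(F)\). The maps \(f\), \(f_F\), and \(u_t\) define on \(\partial(F\times[t,r])\) a class \(c_F\), which is independent of the small number \(t\). These classes are trivial for \(j\le1\), and they satisfy
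\begin{equation}\label{eq:cocycle}
c_F=\theta_F+\sum_{G\in\ch_1F}c_G.
\end{equation}
We claim that
\begin{equation}\label{eq:key}
c_F=0\quad\text{if \(F\) is good,}\qquad\text{and}\qquad\|c_F\|\lesssim\Lambda(F)\quad\text{in general.}
\end{equation}
To prove this, we integrate the pullbacks of the \(\alpha_i\) over \(\partial(F\times[t,r])\) and we let \(t\to0\). With \(F'\) running over the \((j-1)\)-dimensional faces of \(F\), Lemma~\ref{lem:majorant}(ii) gives
\begin{equation}\label{eq:hur}
|\hur c_F|\lesssim\Lambda(F)^j+\sum_{F'}\sum_{G\preceq F'}\Lambda(G)^j+|\per F|\lesssim\Lambda(F)^j.
\end{equation}

Assume that \(j<p-1\). If \(F\) is good, then \(\Pi\circ U\) fills the whole box, so that \(c_F=0\). Iterating~\eqref{eq:cocycle}, we find in general \(c_F=\sum_{G\preceq F}\theta_G\), with finitely many nonzero terms. Proposition~\ref{prop:top}(ii), Lemma~\ref{lem:majorant}(ii), and~\eqref{eq:hur} yield
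\[
\|c_F\|\lesssim\Big(\sum_{G\preceq F}\Lambda(G)^{j+1}\Big)^{1/(j+1)}+\Lambda(F)\lesssim\Lambda(F).
\]

Assume that \(j=p-1\). If \(F\) is bad, then \(1\lesssim\Lambda(F)\), and the claim follows from~\eqref{eq:finker} and~\eqref{eq:hur}. If \(F\) is good, then the cap of \(F\) is mapped by \(\Pi\circ U\). The geometric decay in Lemma~\ref{lem:majorant}(ii), applied to the faces of \(F\), shows that its image has diameter at most \(C\delta\). For small \(\delta\), this image and \(u(\partial F)\) lie in a ball of radius \(\iota\). Since \(b(F)<1\), the cube \(F\) is not a bubble, which means that \(c_F=0\). This proves~\eqref{eq:key}. We note that, for a good cube, \eqref{eq:hur} reads \(|\hur c_F|\le C\delta^j\) with \(C\) independent of \(\delta\). If \(\hur\) is injective, this alone forces \(c_F=0\) for small \(\delta\), and the last term in~\eqref{eq:b} is not needed.

We now define \(f\) on \(T_F\). If \(c_F=0\), we let \(f=f_F\). Otherwise, we insert in \(f_F\) a representative of \(-c_F\) on a concentric cube, without changing the boundary values. By~\eqref{eq:key}, the resulting map is \(C\Lambda(F)/r\)-Lipschitz. Once this is done for all \(j\)-cubes, the class of \(f\) on \(\partial\hat F\) is
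\[
\theta_F-c_F+\sum_{G\in\ch_1F}c_G=0.
\]
We fill \(\hat F\) with \(\Pi\circ U\) if \(F\) and its children are good, and with Proposition~\ref{prop:top}(i) otherwise. This completes the induction. The constants increase with the dimension, but not with the number of scales.

It remains to define \(f\) on the tops of the \(q\)-cubes. We use \(\Pi\circ U\) for the good ones. For a bad one, \(f|_{\partial T_F}\) is homotopic to \(u_t|_{\partial F}\) along \(\partial F\times[t,r]\). It is thus null-homotopic by assumption, and we use Proposition~\ref{prop:top}(i).

On the \(q\)-cell associated with a cube \(F\), we have \(r_F|Df|\lesssim\Lambda(F)\). Moreover, \(\Lambda(F)\gtrsim1\) unless we have filled this cell with \(\Pi\circ U\). Lemma~\ref{lem:skeleton} and~\eqref{eq:grid} give \(\Eext(u)\lesssim\int b^p\,\dd\mu\), which concludes the proof.
\end{proof}

\section{The case of the Hopf invariant}

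In this section, \(\mN=\bS^n\), with \(n\) even and \(p=2n\le m+1\). We start by showing that the choice of \(\omega\) is immaterial.

\begin{lemma}\label{lem:helicity}
If \(\omega,\omega'\in L^2(\bH)\) are closed with trace \(u^\#\alpha\), then \(\cW(\omega')\lesssim\cW(\omega)+\int_\bH|\omega'|^2\).
\end{lemma}

\begin{proof}
The form \(\omega'-\omega\), extended by zero, is closed on \(\R^{m+1}\). Hence it is the differential of \(\beta=\int_0^t\partial_t\lrcorner(\omega'-\omega)\), and \(\|\beta/t\|_{L^2}\lesssim\|\omega'-\omega\|_{L^2}\) by Hardy's inequality. As \(n\) is even, \(\eta=\beta\wedge(\omega+\omega')\) satisfies \(\dd\eta=\omega'\wedge\omega'-\omega\wedge\omega\) in \(\bH\). Since \(\eta/t\in L^1(\bH)\), a cutoff argument shows that this identity persists on \(\R^{m+1}\) after extension by zero. By~\eqref{eq:stokes} and Tonelli's theorem,
\[
\int_{\cC_{2n-1}}\Big|\int_{F\times(0,r_F)}\dd\eta\Big|\,\dd\mu
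\le\int_{\cC_{2n-1}}\int_{\cp F}|\eta|\,\dd\mu
\lesssim\int_\bH\frac{|\eta|}t
\lesssim\int_\bH(|\omega|^2+|\omega'|^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
If \(V\) extends \(u\), then \(V^*\alpha\wedge V^*\alpha=0\). The necessity and the second inequality follow from Proposition~\ref{prop:nec} and Lemma~\ref{lem:helicity}.

Conversely, let \(\omega\) be given. By Lemma~\ref{lem:period}, we have \(\cP(u)\lesssim\cW(\omega)\). By Lemma~\ref{lem:helicity}, we may replace \(\omega\) by a smooth average of its pullbacks under the maps \((x,t)\mapsto(x,t)+te\), with \(e\in\R^{m+1}\) and \(|e|\le\frac14\), which fix \(\partial\bH\). Then \(\omega\) is smooth in \(\bH\), and \(\int_\cC r_F^p\sup_{\hat F}|\omega|^2\,\dd\mu\) is controlled by the original value of \(\cW(\omega)\). We add to~\eqref{eq:b} the term \(r_F\sup_{\hat F}|\omega|^{1/n}\) and, when \(F\in\cC_{2n-1}\), the term \(|\int_{F\times(0,r_F)}\omega\wedge\omega|^{1/p}\).

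We then follow the proof of Theorem~\ref{thm:main}. The finiteness of the Hurewicz kernel was only used there to get \(\|c_F\|\lesssim\Lambda(F)\) for a bad \((p-1)\)-cube \(F\). By~\eqref{eq:lower}, we have \(\|c_F\|^p\lesssim1+|H(c_F)|\), where \(H\) is the Hopf invariant. It therefore suffices to show that \(|H(c_F)|\lesssim\Lambda(F)^p\).

On the boundary of each prism \(\hat G\) with \(G\preceq F\), we pull back \(\alpha\) by \(f\) and by the provisional maps. Since \(n+1<2n\), Lemma~\ref{lem:cell} extends the result to the prism. We obtain a closed, locally flat form \(\xi\) on \(F\times(0,r]\), with \(r_G^n|\xi|\lesssim\Lambda(G)^n\) on the cells associated with any cube \(G\) in this box. By Whitehead's integral formula, for \(t=2^{-\ell}r\) with \(\ell\) large,
\begin{equation}\label{eq:whitehead}
|H(c_F)|=\Big|\int_{F\times[t,r]}\xi\wedge\xi\Big|.
\end{equation}

We now construct a controlled primitive of \(\eta=\xi-\omega\). Consider the cellular \((n-1)\)-cochain on the box which vanishes on the prisms and takes the value \(\int_{G\times(0,r_G)}\eta\) on \(T_G\). By Lemma~\ref{lem:majorant}(ii), this value is bounded by \(C\Lambda(G)^n\). The coboundary of this cochain is the integral of \(\eta\). On prisms, this is immediate. On the top of an \(n\)-cube \(G\), it follows from Stokes' formula, since the integrals of \(\xi\) and of \(\omega\) over \(G\times\{t\}\) both tend to \(\lim_{t\to0}\int_Gu_t^*\alpha\), by Lemma~\ref{lem:period}. We represent the cochain by constant forms on the \((n-1)\)-cells, and we apply Lemma~\ref{lem:cell} on cells of increasing dimension. This gives \(\beta\) with \(\dd\beta=\eta\) and \(r_G^{n-1}|\beta|\lesssim\Lambda(G)^n\) on the cells associated with \(G\).

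Since \(\xi\wedge\xi-\omega\wedge\omega=\dd(\beta\wedge(\xi+\omega))\), we get
\[
\Big|\int_{F\times[t,r]}(\xi\wedge\xi-\omega\wedge\omega)\Big|
\lesssim\Lambda(F)^p+\sum_{F'}\sum_{G\preceq F'}\Lambda(G)^p+\sum_{G\in\ch_\ell F}\Lambda(G)^p,
\]
where \(F'\) runs over the \((p-2)\)-dimensional faces of \(F\). The second term is at most \(C\Lambda(F)^p\) by Lemma~\ref{lem:majorant}(ii), and the third one tends to \(0\) as \(\ell\to+\infty\) by Lemma~\ref{lem:generic}. Together with~\eqref{eq:whitehead} and our choice of \(b\), this gives \(|H(c_F)|\lesssim\Lambda(F)^p\).
\end{proof}

\section{The case of a general target}

For a general target, Proposition~\ref{prop:top} is not available. We shall instead apply Corollary~\ref{cor:shadow} on a fine triangulation of \(Y\). To this end, an algebraic extension has to be glued to \(\Pi\circ U\) and made bounded, without losing the equations~\eqref{eq:MC}. In this section, \(q<p\).

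\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:nec}, it suffices to consider a map \(u\) without topological singularity and an algebraic extension \((\omega_a)_a\), and to prove that
\[
\Eext(u)\lesssim E=\cE(u)+\sum_a\int_\bH|\omega_a|^{p/j_a}.
\]

\emph{Step 1. The choice of the grid.}
We extend \(\omega_a\) by \(\check U^*\tilde\rho_a\) to the lower half-space, where~\eqref{eq:MC} holds as long as \(\check U\) is close to \(\mN\). By the partial converse of the dominated convergence theorem, there are mollifications \(\omega_a^\ell\) and a Borel function \(g\colon\R^{m+1}\to[0,+\infty]\), with \(\int g^p\lesssim E\), such that
\[
\omega_a^\ell\to\omega_a,\quad\dd\omega_a^\ell\to\dd\omega_a,\quad|\omega_a^\ell|\le g^{j_a},\quad\text{and}\quad|\dd\omega_a^\ell|\le g^{j_a+1}
\]
wherever \(g\) is finite. We may assume that~\eqref{eq:MC} holds at all such points of \(\bH\). As \(q<p\), Hardy's inequality shows that \(g_*(x,t)=(\fint_{-t}^tg(x,t')^q\,\dd t')^{1/q}\) satisfies \(\int_\bH g_*^p\lesssim E\).

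Let \(\tau\) be a simplex in the barycentric subdivision of a prism, and let \(\tau_0\) be a proper face of \(\tau\), possibly empty. We write the points of \(\tau\) as \((1-s)y_0+sy_1\), with \(y_0\in\tau_0\) and \(y_1\) in the opposite face. On \(\{s\ge\frac12\}\), we let \(\Psi_{\tau,\tau_0}=(2-2s)y_0+(2s-1)y_1\). We define
\[
b(F)^p=\lambda(F)^p+r_F^p\sum_{\tau\subset\hat F}\Big(\fint_\tau g_*^p+\sum_{\tau_0}\fint_{\tau\cap\{s\ge1/2\}}(g\circ\Psi_{\tau,\tau_0})^p\Big).
\]
For every \((x',t')\) with \(\frac12\le t'\le1\), we have \(\iint g(x+rx',rt')^p\,\dd x\,\dd r\le2\int g^p\), and similarly for \(g_*\). Hence \(\int b^p\,\dd\mu\lesssim E\). We choose \(\Lambda\), \(\cD\), \(Y\), and \(\Phi\) as in Section~\ref{sect:main}. Let \(A\subset Y\) be the union of the prisms of the good cubes of dimension at most \(q-1\). Since \(q-1<p-1\), the set \(A\) contains all the points of \(\bH\) lying vertically below its points.

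\emph{Step 2. Gluing the forms to \(\Pi\circ U\).}
Each simplex of \(Y\) meets \(A\) along a single face, possibly empty. We may thus write the points of \(Y\) as \((1-s)y_0+sy_1\), where \(y_0=(x_0,t_0)\in A\) and \(s\) is the sum of the barycentric coordinates at the vertices outside \(A\). We define a Lipschitz map \(\Psi\colon Y\to\R^{m+1}\) by
\[
\Psi=\begin{cases}
(x_0,-t_0)&\text{if \(s\le\frac14\),}\\
(x_0,(8s-3)t_0)&\text{if \(\frac14\le s\le\frac12\),}\\
(2-2s)y_0+(2s-1)y_1&\text{if \(s\ge\frac12\).}
\end{cases}
\]
Whenever \(\Psi\) takes a value in the lower half-space, \(\check U\) is close to \(\mN\) there. Let \(\bar g=g\circ\Psi\) on \(\{s>\frac14\}\) and \(\bar g=1/t\) on the rest of \(Y\). Let \(\mathfrak m\) be the measure with density \(\bar g^p\) with respect to the \(q\)-dimensional measure on \(Y\cap\{s\ge\frac12\}\). With \(\sigma\) running over the \(q\)-cells, the definition of \(b\) gives
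\begin{equation}\label{eq:two}
\sum_\sigma r_\sigma^{m+1-q}\,\mathfrak m(\sigma)\lesssim E
\qquad\text{and}\qquad
\int_{\sigma\cap\{s\le1/2\}}\bar g^q\lesssim1.
\end{equation}
Indeed, the first estimate follows from~\eqref{eq:grid}. In the second one, the region \(\frac14\le s\le\frac12\) contributes terms of the form \(r_\sigma^q\fint_\tau g_*^q\) with \(\tau\subset A\), and these are bounded by \(C\delta^q\).

On the neighborhood of \(Y\) where the coordinates discarded by \(\Phi\) have a sum smaller than \(\frac12\), the map \(\Phi\) is Lipschitz. For the balls \(B_\varrho(z)\) in this neighborhood, with \(z=(x,t)\) and \(\varrho\le t/2\), Fubini's theorem on each simplex yields
\begin{equation}\label{eq:fubini}
\varrho^q\fint_{B_\varrho(z)}(\bar g\circ\Phi)^q\lesssim\int_{Y\cap B_{C\varrho}(\Phi(z))}\bar g^q.
\end{equation}
There, we let \(\xi_a=(\Psi\circ\Phi)^*\omega_a\), so that \(|\xi_a|\lesssim(\bar g\circ\Phi)^{j_a}\). Since \(j_a+1\le q\), dominated convergence along the \(\omega_a^\ell\) shows that \((\xi_a)_a\) solves~\eqref{eq:MC} in the sense of distributions. Near \(A\), these forms are flat, and their restrictions to \(A\) are the \((\Pi\circ U)^*\rho_a\).

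\emph{Step 3. The scale of regularity.}
For a small constant \(c>0\) and \(z=(x,t)\in\bH\), we let
\[
h(z)=\sup\{\varrho\le ct:\varrho^{p-q}\,\mathfrak m(B_\varrho(z))\le1\}.
\]
This function is positive, because \(p>q\), and \(1\)-Lipschitz. By H\"older's inequality and~\eqref{eq:two},
\begin{equation}\label{eq:small}
\int_{Y\cap B_{h(z)}(z)}\bar g^q\lesssim1.
\end{equation}
We claim that, if \(\sigma^*\) is the \(cr_\sigma\)-neighborhood of the \(q\)-cell \(\sigma\), then
\begin{equation}\label{eq:h}
\int_\sigma h^{-p}\lesssim r_\sigma^{q-p}+\mathfrak m(\sigma^*).
\end{equation}
The first term accounts for the region where \(h\ge ct/2\). In the remaining region, we choose for each dyadic number \(\varrho\) a maximal \(\varrho\)-separated subset of \(\{\varrho\le h<2\varrho\}\), and we consider the balls of radius \(2\varrho\) around its points. This gives finitely many balls, and the integral is at most a constant times the sum of \(\varrho^{q-p}\) over all of them. By definition of \(h\), each of these balls \(B\) satisfies \(\varrho^{q-p}\lesssim\mathfrak m(B)\). We select a maximal disjoint subfamily, starting from the \emph{smallest} radii. Every ball meets a selected ball which is not larger, and a selected ball meets a bounded number of balls of each equal or larger radius. Since \(q<p\), the total sum is bounded by a constant times the sum over the selected balls, which proves~\eqref{eq:h}.

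\emph{Step 4. Regularization.}
We work on \(O=\{z:\dist(z,Y)<\varepsilon h(z)\}\), where the small constant \(\varepsilon\) is tacitly reduced a bounded number of times. For \(1\le j\le q\), we say that a \(j\)-form \(\xi\) belongs to the Morrey class \(M_j\) if
\[
\varrho^q\fint_{B_\varrho(z)}|\xi|^{q/j}\lesssim1\quad\text{whenever \(B_\varrho(z)\subset O\) and \(\varrho\le\varepsilon h(z)\),}
\]
and that it is \emph{tame} if \(|\xi|\lesssim h^{-j}\). Tame forms belong to \(M_j\). By~\eqref{eq:fubini} and~\eqref{eq:small}, we have \(\xi_a\in M_{j_a}\). H\"older's inequality gives \(M_i\wedge M_j\subset M_{i+j}\) for \(i+j\le q\). By mollification, the forms \(\xi\in M_j\) with \(\dd\xi\in M_{j+1}\) obey the Leibniz rule up to degree \(q\). Together with the constants, they thus form a differential algebra, in which the degrees larger than \(q\) are set to zero.

Let \(\tilde h\) be a smooth function, comparable to a sufficiently small multiple of \(h\), with \(|D\tilde h|\le\frac12\). Averaging the pullbacks under \(z\mapsto z+\tilde h(z)e\), for \(|e|\le1\), against a mollifier, and doing the same with the straight homotopies, gives de Rham's operators \(R\) and \(S\). They satisfy \(\xi-R\xi=\dd S\xi+S\dd\xi\), and
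\[
|R\xi(z)|\lesssim\fint_{B_{\tilde h(z)}(z)}|\xi|,
\qquad
|S\xi(z)|\lesssim\int_{B_{\tilde h(z)}(z)}\frac{|\xi(y)|}{|y-z|^m}\,\dd y.
\]
Hence \(R\) sends \(M_j\) to tame forms, and \(S\) preserves tameness. Moreover, \(S\) sends \(M_j\) to \(M_{j-1}\) for \(2\le j\le q-1\). This is Adams' theorem~\cite{Ad}, according to which the Riesz potential of order \(1\) on \(\R^{m+1}\) satisfies, for \(1<e<q\le m+1\) and \(\frac1{e^*}=\frac1e-\frac1q\),
\[
\sup_{B_\varrho}\Big(\varrho^q\fint_{B_\varrho}|I_1\psi|^{e^*}\Big)^{1/e^*}\lesssim\sup_{B_\varrho}\Big(\varrho^q\fint_{B_\varrho}|\psi|^e\Big)^{1/e}.
\]

Let \(\chi\) be a Lipschitz function of \(s\circ\Phi\), equal to \(0\) where \(s\circ\Phi\le\frac1{16}\) and to \(1\) where \(s\circ\Phi\ge\frac18\), so that \(\dd\chi\) is tame. By induction on \(a\), we construct solutions \(\Xi_a\) of~\eqref{eq:MC} on \(O\times[0,1]\). They are polynomials in the last variable \(\theta\) and in \(\dd\theta\), with coefficients in the above algebra; they restrict to \(\xi_a\) at \(\theta=0\), and to tame forms \(\xi'_a\) at \(\theta=1\).

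Let \(J\) denote the integration along the fiber from \(0\) to \(\theta\), so that \(\dd J\Xi+J\dd\Xi=\Xi-\Xi|_{\theta=0}\). The form \(P_a(\Xi)\) only involves the previous generators, and it is closed because \(\dd^2v_a=0\). Therefore \(\dd(\xi_a+JP_a(\Xi))=P_a(\Xi)\). Let \(\zeta_a\) be the restriction of \(\xi_a+JP_a(\Xi)\) to \(\theta=1\). Then \(\zeta_a\in M_{j_a}\), and \(\dd\zeta_a=P_a(\xi')\) is tame. We set
\[
\Xi_a=\xi_a+JP_a(\Xi)-\dd(\theta\chi S\zeta_a).
\]
It solves~\eqref{eq:MC}, and its restriction to \(\theta=1\) is
\[
\xi'_a=\chi(R\zeta_a+S\dd\zeta_a)+(1-\chi)\zeta_a-\dd\chi\wedge S\zeta_a.
\]
The first term is tame. The other ones are supported in \(\{s\circ\Phi\le\frac18\}\). Now, the \(\xi_a\) are tame on \(\{s\circ\Phi<\frac14\}\), and \(R\) and \(S\) only involve distances much smaller than \(t\). By induction, all the coefficients are thus tame around \(\{s\circ\Phi\le\frac18\}\), and \(\xi'_a\) is tame. As \(\chi S\zeta_a\in M_{j_a-1}\) has differential \(\zeta_a-\xi'_a\in M_{j_a}\), the induction is complete.

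Near \(A\), where \(\chi=0\), we find inductively that \(\Xi_a=\xi_a\). Restricting the \(\xi'_a\) to \(Y\), we obtain locally flat solutions of~\eqref{eq:MC} such that
\begin{equation}\label{eq:tame}
|\xi'_a|\lesssim h^{-j_a}\quad\text{on \(Y\)}\qquad\text{and}\qquad\xi'_a=(\Pi\circ U)^*\rho_a\quad\text{on \(A\).}
\end{equation}

\emph{Step 5. From forms to a map.}
We subdivide the prisms into maximal dyadic cubes of \(\R^{m+1}\) whose diameter is at most a tenth of the infimum of \(h\) on them. As \(h\) is \(1\)-Lipschitz, adjacent cubes have comparable sizes. Coning from the centers of the faces, we get a triangulation of \((Y,A)\) by uniformly nondegenerate simplices of size comparable to \(h\). When these simplices are given their standard metric, the forms~\eqref{eq:tame} are uniformly bounded, and \(\Pi\circ U\) is uniformly Lipschitz on the simplices of \(A\).

Given finitely many cells of \(Y\), let \(K\) be the smallest subcomplex that contains them, and that contains \(\hat F\) whenever it contains the top of a bad cube \(F\) of dimension at most \(q-1\). It is finite, since only finitely many \(G\preceq F\) are bad. Let \(K_0=K\cap A\), and let \(K'\) be obtained from \(K\) by removing the interiors of the tops of the \(q\)-cubes. Then \(K'\) collapses onto \(K_0\): we push in the prisms of the bad cubes from their tops, by decreasing size and then by decreasing dimension. Hence \(H^i(K,K_0;\R)=0\) for \(i<q\), and \(\Pi\circ U\) extends continuously from \(K_0\) to \(K'\). If \(F\) is a \(q\)-cube with \(T_F\subset K\), then \(\partial F\times(0,r_F]\subset K'\cup A\). As \(u\) has no topological singularity, the extension is null-homotopic on \(\partial T_F\), and it extends to \(K\).

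Corollary~\ref{cor:shadow} now provides an extension of \(\Pi\circ U|_{K_0}\) to \(K\) whose derivative is bounded by \(C/h\), with \(C\) independent of \(K\). By the Arzel\`a--Ascoli theorem and a diagonal argument, we obtain \(f\colon Y\to\mN\) with \(f=\Pi\circ U\) on \(A\) and \(|Df|\lesssim1/h\). The top of a good \(q\)-cube has its boundary in \(A\), and we replace \(f\) by \(\Pi\circ U\) on it.

We finally apply Lemma~\ref{lem:skeleton}, where \(\mathcal S\) is the family of the \(q\)-cells that come from bad cubes. By~\eqref{eq:h}, \eqref{eq:two}, and~\eqref{eq:grid},
\[
\Eext(u)\lesssim E+\sum_{F\in\cD\text{ bad}}r_F^{m+1-p}+\sum_\sigma r_\sigma^{m+1-q}\,\mathfrak m(\sigma^*)\lesssim E,
\]
which concludes the proof.
\end{proof}

\end{document}
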